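\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem*{convention}{Convention and Notation}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbf A}
\newcommand{\G}{\mathbf G}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\BSR}{BSR}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\title[Holonomic $\cD$-modules in Positive Characteristic]{Bernstein--Sato Roots and Geometric Origin of Holonomic $\cD$-modules in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
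Let $M$ be a finitely generated $\cD$-module on affine space over a perfect field of characteristic $p$. We prove that three conditions on $M$ are equivalent: it is holonomic in the sense of Bavula and Lyubeznik; its homogenization satisfies a uniform bound on Bernstein--Sato roots of finite level; it is a quotient of the Gauss--Manin system, along a torus, of a product of pullbacks of explicit rank one modules on the affine line.

On any smooth variety, we show that holonomic modules have finitely many Bernstein--Sato roots. This removes the Frobenius structure from the finiteness theorems of Bitoun and Takeuchi. The finiteness of roots and the local Gauss--Manin description apply to all stratified bundles on smooth proper varieties and to all regular singular stratified bundles.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In the complex theory of $\cD$-modules, holonomicity is a growth condition, and its first major consequence is the existence of $b$-functions. Being of geometric origin is far more restrictive. The Bombieri--Dwork conjecture predicts that, for connections over number fields, it is detected by a second growth condition, which bounds the denominators of the divided powers $\partial^j/j!$; see \cite{And89}.

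In characteristic $p$, Musta\c{t}\u{a} \cite{Mus09} and Bitoun \cite{Bit18} developed a Bernstein--Sato theory for the structure sheaf. In Bitoun's version the roots are $p$-adic integers. Takeuchi \cite{Tak26} defined a set $\BSR(N,f)\subset\Z_p$ for any $\cO_X$-submodule $N$ of any $\cD_X$-module $M$, together with finite-level sets $\BSR^{(m)}(N,f)\subset\Z_{\ge0}$. He proved that $\BSR(N,f)$ is finite when $N$ is coherent and $M$ is a locally finitely generated unit (lfgu) $F^e$-module on a smooth variety. His argument passes through a boundedness assumption: the number of elements of $\BSR^{(m)}(N,f)\cap[0,p^m)$ should be bounded in $m$.

Unit Frobenius modules form a small class. It excludes $x^\alpha$ for irrational $\alpha\in\Z_p$, and it excludes every stratified bundle that is not periodic under Frobenius. Larger classes of finite length modules were introduced by B\o gvad \cite{Bog02} on smooth varieties, and by Bavula \cite{Bav09} and Lyubeznik \cite{Lyu11} on affine space; see also \cite{Zha26}. In this paper we show that a uniform version of Takeuchi's assumption \emph{characterizes} holonomicity in the sense of Bavula and Lyubeznik. We also show that, unlike in the complex setting, every holonomic module is obtained by integration from modules of rank one.

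\medskip

We now state the results. Let $k$ be a perfect field of characteristic $p$. For a sequence $c=(c_m)_{m\ge0}$ in $k$, put
\[
\kappa_m=\prod_{j\ge m}(1+c_jt)^{p^j}\in k[[t]],\qquad K(c)=\bigcup_{m\ge0}k[t]\,\kappa_m .
\]
Then $K(c)$ is a $\cD_{\A^1}$-submodule of $k[[t]]$ of generic rank one. We call a $\cD$-module on a smooth affine variety $X$ \emph{hypergeometric} if it has the form
\[
\pi_+\bigl(z_0^*K(c^{0})\otimes\cdots\otimes z_s^*K(c^{s})\bigr).
\]
Here $T$ is a split torus, $z_0,\dots,z_s\colon X\times T\to\A^1$ are morphisms, $c^0,\dots,c^s$ are sequences in $k$, and $\pi_+$ is the direct image along the projection $\pi\colon X\times T\to X$.

For $X=\A^n$, let $\cF_j$ be the span of the operators $x^a\partial^{[b]}$ with $|a|+|b|\le j$. Let $\rho\colon\{x_0\ne0\}\subset\A^{n+1}\to\A^n$ be the map $(x_1/x_0,\dots,x_n/x_0)$. The \emph{homogenization} of a $\cD_{\A^n}$-module $M$ is
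\[
\widetilde M=\rho^*M=\bigoplus_{d\in\Z}x_0^dM,
\]
regarded as a $\cD$-module on $\A^{n+1}$. We identify $M$ with its part of degree $0$.

\begin{thm}\label{A}
Let $M$ be a $\cD_{\A^n}$-module generated by $u_1,\dots,u_s$, and let $U$ be their $k$-span. The following are equivalent:
\begin{enumerate}
\item $M$ is holonomic in the sense of Bavula and Lyubeznik: $\dim_k\cF_jU=O(j^n)$.
\item There is a constant $L$ such that, in $\widetilde M$,
\[
\#\bigl(\BSR^{(m)}(\cO\cdot gu_l,\,x_i)\cap[0,p^m)\bigr)\le L
\]
for all $m\ge1$, all $l$ and $i$, and all monomials $g$ in $x_0,\dots,x_n$.
\item $M$ is a quotient of a hypergeometric module.
\item $M$ has a bounded root (Definition~\ref{root}).
\end{enumerate}
Moreover, (3) and (4) are equivalent on every smooth affine variety.
\end{thm}

Condition (4) is Zariski local. We use it to define holonomic modules on arbitrary smooth varieties.

\begin{thm}\label{B}
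Let $M$ be a holonomic $\cD$-module on a smooth variety $X$, and let $f\in\Gamma(X,\cO_X)$ be nonzero.
\begin{enumerate}
\item There is a constant $L$ such that $\#\BSR(N,f)\le L$ for every coherent $\cO_X$-submodule $N\subset M$.
\item There is a finite set $\Sigma\subset\Z_p$ such that $\BSR(N,f)\subset\Sigma+\Z$ for every such $N$.
\item If $F^{e*}M\cong M$ for some $e\ge1$, then all these roots are rational.
\end{enumerate}
\end{thm}

Every lfgu $F^e$-module is holonomic. For such modules, rationality is proved in \cite{Tak26} when $N$ is a root of $M$; part (3) allows any coherent $N$. The next result supplies many examples without Frobenius structure. A \emph{stratified bundle} is an $\cO$-coherent $\cD$-module.

\begin{thm}\label{C}
Every regular singular stratified bundle is holonomic. In particular, this holds for every stratified bundle on a smooth proper variety. Such a bundle, and each of its local cohomology modules, satisfies Theorem~\ref{B} and is locally a quotient of a hypergeometric module.
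\end{thm}

The implication (1)$\Rightarrow$(3) of Theorem~\ref{A} can be viewed as a characteristic $p$ counterpart of the Bombieri--Dwork conjecture. The analogy has two limitations: the description is local, and the integrand has coefficients $K(c)$ rather than constant coefficients. We do not construct a duality or a $V$-filtration, and we treat only varieties over perfect fields.

\medskip

Let us indicate the method and what it borrows. A bounded root is a sequence of subspaces of bounded dimension in the successive Frobenius descents of $M$. Measuring a $\cD$-module through its descents is B\o gvad's idea \cite{Bog02}, and he proved finiteness and stability results for his filtration holonomic modules. Section~\ref{S3} establishes the corresponding facts for our definition, and we claim no novelty for them. Its main estimate is Anderson's contraction principle \cite{And00}, which is also used in \cite{Bli13,Tak26}.

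There are two further ingredients. First, a lexicographic count turns bounds on Bernstein--Sato roots into a bound on the number of generators of each descent at the vertex of a cone. Second, a bounded root gives a sequence of matrices, and we realize these as the matrices of Cartier operators twisted by \emph{scalar} Laurent polynomials. This reverses the passage from constant terms to automata \cite{RZ14}, and is in the spirit of Furstenberg's theorem on diagonals \cite{Fur67}.

The paper is organized as follows. Section~\ref{S2} recalls Frobenius descent, and Section~\ref{S3} studies bounded roots. Section~\ref{S4} proves Theorem~\ref{B} and the equivalence (2)$\Leftrightarrow$(4). Section~\ref{S5} proves (3)$\Leftrightarrow$(4), and Section~\ref{S6} proves Theorem~\ref{C}.

\begin{convention}
Varieties are integral, separated and of finite type over $k$. We write $F$ for the absolute Frobenius and $\cD$ for the full ring of Grothendieck differential operators. All $\cD$-modules are quasi-coherent left modules. On an affine variety we identify them with their global sections. For a $k$-subspace $E$ of a commutative $k$-algebra, we put $E^{[m]}=\{a^{p^m}\mid a\in E\}$, which is again a $k$-subspace. A product of subspaces means the span of the products.
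\end{convention}

\section{Preliminaries on Frobenius Descent}\label{S2}

Unless stated otherwise, $X=\Spec R$ is a smooth affine variety. Put $R_m=R^{p^m}$ and $\cD^{(m)}=\End_{R_m}(R)$, so that $\cD=\bigcup_m\cD^{(m)}$.

\subsection{Descents}
For a $\cD$-module $M$, set
\[
M_{(m)}=\{v\in M\mid P(av)=P(a)v\text{ for all }a\in R,\ P\in\cD^{(m)}\}.
\]
We use the following standard facts; see \cite{Gie75} and \cite[\S3.1]{Tak26}.
\begin{itemize}
\item The maps $R_m\otimes_{R_{m+1}}M_{(m+1)}\to M_{(m)}$ are isomorphisms, and $M\mapsto(M_{(m)})_m$ is an equivalence onto the category of such systems.
\item Pullbacks and tensor products are computed termwise. In particular, if $v\in M_{(m)}$ and $v'\in M'_{(m)}$, then $1\otimes v\in(\varphi^*M)_{(m)}$ and $v\otimes v'\in(M\otimes M')_{(m)}$.
\item The functor $F^*$ shifts the system. It is an exact autoequivalence which preserves supports.
\end{itemize}

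For $\alpha\in\Z_p$, let $\alpha_m\in[0,p^m)$ be its residue modulo $p^m$. For $0\ne f\in R$, the $\cD$-module $R_ff^\alpha$ is the free $R_f$-module on a symbol $f^\alpha$, with $f^{-\alpha_m}f^\alpha$ in the $m$-th descent. Up to isomorphism it depends only on $\alpha$ modulo $\Z$, and $F^*(R_ff^\alpha)\cong R_ff^{p\alpha}$. We write $M^\alpha=M\otimes_RR_ff^\alpha$.

\subsection{Cartier Operators}
Since $R$ is finite projective over $R_1$, there are finitely many $e_i\in R$ and $C_i\in\Hom_{R_1}(R,R_1)$ with $a=\sum_ie_iC_i(a)$ for all $a\in R$. Fix such a choice, and define $k$-linear maps
\[
C_{i,m}\colon M_{(m)}\to M_{(m+1)},\qquad a^{p^m}v\mapsto C_i(a)^{p^m}v\quad(a\in R,\ v\in M_{(m+1)}).
\]
They commute with $\cD$-linear maps, and
\begin{equation}\label{expand}
u=\sum_ie_i^{p^m}C_{i,m}(u)\qquad(u\in M_{(m)}).
\end{equation}
For a finite-dimensional subspace $U\subset M$, define
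\[
U_0=U,\qquad U_{m+1}=\sum_iC_{i,m}(U_m)\subset M_{(m+1)}.
\]

\begin{lem}\label{gen}
Let $B$ be the span of the $e_i$. Then $U_m\subset B^{[m]}U_{m+1}$ and $RU_m=\cD^{(m)}U$.
\end{lem}
\begin{proof}
The first claim is \eqref{expand}, and it gives $U\subset RU_m$. The module $RU_m$ is $\cD^{(m)}$-stable because $U_m\subset M_{(m)}$. Conversely, each composite $C_{i_m,m-1}\cdots C_{i_1,0}$ is the action of an element of $\Hom_{R_m}(R,R_m)\subset\cD^{(m)}$.
\end{proof}

On affine space we take for the $e_i$ the monomials with exponents less than $p$. Each $u\in M$ then has a unique expansion $u=\sum_bx^bu_b$ with $0\le b_i<p^m$ and $u_b\in M_{(m)}$. The space $U_m$ is spanned by the components $u_b$ of the elements of $U$.

Fix a finite-dimensional subspace $A\subset R$ which contains $1$ and generates $R$ as a $k$-algebra. For a real number $d\ge0$, write $A^d=A^{\lfloor d\rfloor}$.

\begin{lem}[cf.\ \cite{And00}]\label{gauge}
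There is a constant $c$ such that $C_i(A^d)\subset(A^{d/p+c})^{[1]}$ for all $i$ and $d$.
\end{lem}
\begin{proof}
A monomial of degree at most $d$ in a basis of $A$ can be written as $a^pb$, where $a\in A^{d/p}$ and $b$ is a monomial with exponents less than $p$. We have $C_i(a^pb)=a^pC_i(b)$, and there are only finitely many elements $C_i(b)$.
\end{proof}

\section{Holonomic Modules}\label{S3}

\subsection{Bounded Roots}
\begin{defn}\label{root}
A \emph{bounded root} of a $\cD$-module $M$ is a sequence of $k$-subspaces $V_m\subset M_{(m)}$ such that:
\begin{enumerate}
\item $\sup_m\dim_kV_m<\infty$;
\item there is a finite-dimensional $E\subset R$ with $V_m\subset E^{[m]}V_{m+1}$ for all $m$;
\item $M=\bigcup_mRV_m$.
\end{enumerate}
We call $M$ \emph{holonomic} if it has a bounded root.
\end{defn}

\begin{example}\label{ex}
The lines $k\kappa_m$ form a bounded root of $K(c)$. The lines $kf^{-\alpha_m-p^m}f^\alpha$ form a bounded root of $R_ff^\alpha$.

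Let $M$ be an lfgu $F^e$-module with Frobenius action $\Phi$. Let $V$ be a finite-dimensional subspace generating a root of $M$ over $R$. Then $V_m=\Phi^{\lceil m/e\rceil}(V)$ is a bounded root. Indeed, $V\subset E\Phi(V)$ for some finite-dimensional $E\ni1$, and we can apply powers of $\Phi$ to this inclusion.
\end{example}

\begin{lem}\label{absorb}
Let $M$ be holonomic. For each $d\ge0$, there are subspaces $W_m(d)\subset M_{(m)}$ and a constant $\lambda(d)$ with the following properties:
\begin{enumerate}
\item $\dim_kW_m(d)\le\lambda(d)$ and $C_{i,m}W_m(d)\subset W_{m+1}(d)$.
\item For every finite-dimensional $U\subset M$, we have $(A^{dp^m}U)_m\subset W_m(d)$ for all $m\gg0$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose a bounded root. We may take $E=A^{d_0}$ for an integer $d_0$. Put $c_1=c+d_0$. Since $(A^x)^{[m]}V_m\subset(A^{x+d_0})^{[m]}V_{m+1}$, Lemma~\ref{gauge} gives
\begin{equation}\label{contract}
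C_{i,m}\bigl((A^x)^{[m]}V_m\bigr)\subset(A^{x/p+c_1})^{[m+1]}V_{m+1}.
\end{equation}
Hence $W_m(d)=(A^{d+2c_1+1})^{[m]}V_m$ satisfies (1).

For (2), choose $b$ and $l$ with $U\subset A^bV_l$. Replacing $V_0,\dots,V_{l-1}$ by $V_l$ preserves \eqref{contract}. Iterating it gives
\[
(A^{dp^m}U)_m\subset(A^{d+b/p^m+2c_1})^{[m]}V_m\qquad(m\ge l).
\]
This proves (2) once $p^m\ge b$.
\end{proof}

\begin{prop}\label{basic}
A $\cD$-module $M$ is holonomic if and only if it is generated by a finite-dimensional subspace $U$ with $\sup_m\dim U_m<\infty$. In that case, $\sup_m\dim U_m<\infty$ for every finite-dimensional $U\subset M$, and $M$ has finite length. Submodules, quotients and finite direct sums of holonomic modules are holonomic.
\end{prop}
\begin{proof}
If $\dim U_m$ is bounded, then $(U_m)_m$ is a bounded root of $\cD U$ by Lemma~\ref{gen}.

Now let $M$ be holonomic. Lemma~\ref{absorb} bounds $\dim U_m$ for every $U$. Consider a chain $M_0\subsetneq\cdots\subsetneq M_s$ of submodules, and choose $u_j\in M_j\setminus M_{j-1}$. For $m\gg0$, the space $(ku_j)_m$ lies in $M_j\cap W_m(0)$. It does not lie in $M_{j-1}$, because $u_j\in R(ku_j)_m$. Thus the spaces $M_j\cap W_m(0)$ increase strictly, and $s\le\lambda(0)$.

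It follows that every submodule of $M$ is finitely generated, hence holonomic. For quotients and direct sums, take images and direct sums of bounded roots.
\end{proof}

\begin{prop}\label{ops}
The following statements hold:
\begin{enumerate}
\item Tensor products, and pullbacks along morphisms of smooth affine varieties, preserve holonomicity.
\item A holonomic module on $\Spec R_f$ is holonomic on $\Spec R$.
\item Holonomicity is Zariski local, and local cohomology preserves it.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Take the images of $V_m\otimes_kV_m'$ and of $1\otimes V_m$.

(2) Let $(V_m)$ be a bounded root over $R_f$, with coefficient space $E$. Choose $b\ge0$ such that $E'=f^{b(p-1)}E\subset fR$, and put $V'_m=f^{-bp^m}V_m$. Then $V_m'\subset E'^{[m]}V'_{m+1}$. In particular, $f^{-p^m}RV_m'\subset RV'_{m+1}$. So $\bigcup_mRV_m'$ is an $R_f$-module containing every $V_m$, and it equals $M$.

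(3) Restriction to an affine open subset preserves holonomicity by (1). Conversely, suppose that $f_1,\dots,f_s$ generate the unit ideal and that each $M_{f_j}$ is holonomic. Then $M\subset\bigoplus_jM_{f_j}$ is holonomic by (2) and Proposition~\ref{basic}. Finally, the \v{C}ech complex exhibits local cohomology modules as subquotients of finite sums of localizations.
\end{proof}

Accordingly, a $\cD$-module on a smooth variety is called \emph{holonomic} if it is so on the members of an affine open covering.

\subsection{Comparison with the Bernstein Filtration}
\begin{proof}[Proof of Theorem~\ref{A}, (1)$\Leftrightarrow$(4)]
By Lucas' theorem, the operator $u\mapsto u_b$ extracting a component of level $m$ is
\[
\Bigl(\prod_{i=1}^n\sum_{j<p^m}(-x_i)^j\partial_i^{[j]}\Bigr)\partial^{[b]}\in\cF_{3np^m}.
\]
Hence $\bigoplus_{0\le b_i<p^m}x^bU_m\subset\cF_{4np^m}U$, and
\[
p^{mn}\dim U_m\le\dim\cF_{4np^m}U .
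\]
So (1) implies that $\dim U_m$ is bounded.

Conversely, let $p^{m-1}\le j<p^m$. The operators in $\cF_j$ lie in $\cD^{(m)}$, so they act on $\sum x^bu_b$ through the monomials $x^b$. Thus
\[
\cF_jU\subset k[x]_{\le(n+1)p^m}\cdot U_m .
\]
If $\dim U_m$ is bounded, the right-hand side has dimension $O(j^n)$. We conclude by Proposition~\ref{basic}.
\end{proof}

\section{Bernstein--Sato Roots}\label{S4}

Let $N$ be a finitely generated $R$-submodule of a $\cD$-module $M$. By definition,
\[
\BSR^{(m)}(N,f)=\{a\in\Z_{\ge0}\mid\cD^{(m)}f^{a+1}N\ne\cD^{(m)}f^aN\}.
\]
The set $\BSR(N,f)$ is defined in \cite[\S4]{Tak26} using the graph embedding. We need only the following two descriptions, proved in \cite[\S\S4.1--4.2]{Tak26}.
\begin{itemize}
\item[(R1)] $\alpha\in\BSR(N,f)$ if and only if $\alpha_m\in\BSR^{(m)}(N,f)$ for all $m\ge1$.
\item[(R2)] For $\alpha\notin\Z$, we have $\alpha\in\BSR(N,f)$ if and only if $\cD(fN\cdot f^\alpha)\ne\cD(N\cdot f^\alpha)$ in $M^\alpha$.
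\end{itemize}

\subsection{Finiteness and Rationality}
\begin{lem}\label{count}
Let $M$ be holonomic, let $f\in A^d$, and let $d'\ge0$. For all $m\gg0$, depending on $N$, and for all $g\in A^{d'p^m}$, we have
\[
\#\bigl(\BSR^{(m)}(gN,f)\cap[0,p^m)\bigr)\le\lambda(d+d').
\]
\end{lem}
\begin{proof}
Write $N=RU$ with $U$ finite-dimensional, and put $W=W_m(d+d')$. For $0\le a\le p^m$, Lemmas~\ref{gen} and~\ref{absorb} give
\[
\cD^{(m)}f^agN=R\,(f^agU)_m,\qquad(f^agU)_m\subset W.
\]
So each module $\cD^{(m)}f^agN$ is generated by its intersection with $W$. Every strict step in this descending chain therefore lowers the dimension of that intersection.
\end{proof}

\begin{lem}\label{simple}
Let $M$ be simple with $M_f\ne0$. Let $N\ne0$ and $\alpha\notin\Z$. Then $M^\alpha$ is simple if and only if $(\alpha+\Z)\cap\BSR(N,f)=\emptyset$.
\end{lem}
\begin{proof}
The map $M\to M_f$ is injective, and $M_f$ is simple on $\Spec R_f$. Hence so is its twist $M^\alpha$. For $j\in\Z$, put $P_j=\cD(f^jN\cdot f^\alpha)\ne0$.

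A nonzero submodule of $M^\alpha$ becomes all of $M^\alpha$ after inverting $f$. It therefore contains $P_j$ for $j\gg0$. On the other hand, $\bigcup_jP_j$ is an $R_f$-module, because $f^{-p^m}$ commutes with $\cD^{(m)}$. So $\bigcup_jP_j=M^\alpha$. It follows that $M^\alpha$ is simple if and only if all the $P_j$ coincide. Now apply (R2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
A root is defined by the strictness of an inclusion of sheaves, so we may pass to a finite affine covering and assume $X=\Spec R$.

(1) Finitely many distinct $p$-adic integers have distinct residues modulo $p^m$ for $m\gg0$. By (R1) and Lemma~\ref{count}, we may take $L=\lambda(d)$, where $f\in A^d$.

(2) Each $M^\alpha$ is holonomic by Example~\ref{ex} and Proposition~\ref{ops}. Let $\Sigma(M)\subset\Z_p/\Z$ be the set of classes $\alpha$ for which $M^\alpha$ has a composition factor supported on $\{f=0\}$. By (R2), every root of every $N$ is an integer or has its class in $\Sigma(M)$.

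The functor $M\mapsto M^\alpha$ is exact. To prove that $\Sigma(M)$ is finite, we may therefore assume that $M$ is simple. If $M_f=0$, then $\Sigma(M)$ is empty. Otherwise it is finite by Lemma~\ref{simple} and (1).

(3) We have $F^{e*}(M^\alpha)\cong M^{p^e\alpha}$. So the finite set $\Sigma(M)$ is stable under multiplication by $p^e$. If the class of $\alpha$ lies in $\Sigma(M)$, then $(p^{ea}-p^{eb})\alpha\in\Z$ for some $a>b$, and $\alpha\in\Q$.
\end{proof}

\subsection{The Converse}
\begin{proof}[Proof of Theorem~\ref{A}, (2)$\Leftrightarrow$(4)]
Put $S=k[x_0,\dots,x_n]$ and $S_m=S^{p^m}$.

Assume (4). Then $\widetilde M$ is holonomic by Proposition~\ref{ops}. Write a monomial as $g=g'h^{p^m}$, where the exponents of $g'$ are less than $p^m$. Since $h^{p^m}$ commutes with $\cD^{(m)}$, we have
\[
\BSR^{(m)}(Sgu_l,x_i)\subset\BSR^{(m)}(Sg'u_l,x_i).
\]
Apply Lemma~\ref{count} with $A$ spanned by $1,x_0,\dots,x_n$, with $d=1$ and with $d'=n+1$. This gives a bound for $m\gg0$ which is independent of $g$. For the finitely many remaining $m$, the cardinality is at most $p^m$. This proves (2).

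\medskip

Assume (2), and fix $u=u_l$ and $m\ge1$. Let $\tau\in\Hom_{S_m}(S,S_m)$ extract the component of $(x_0\cdots x_n)^{p^m-1}$. It generates $\Hom_{S_m}(S,S_m)$ as a right $S$-module, so
\begin{equation}\label{tau}
\tau\,\cD^{(m)}=\tau S .
\end{equation}
Consider the $S_m$-module $H=\tau(Su)$ and the vector space
\[
Q=H/(x_0^{p^m},\dots,x_n^{p^m})H .
\]
For $b\in\Z_{\ge0}^{n+1}$, let $\theta(b)\in Q$ be the class of $\tau(x^bu)$. It vanishes unless $b\in[0,p^m)^{n+1}$. Call $b$ \emph{essential} if $\theta(b)$ is not in the span of the $\theta(b')$ with $b'$ lexicographically larger than $b$. The classes $\theta(b)$ with $b$ essential span $Q$.

Let $b$ be essential, let $0\le i\le n$, and put $g=x_0^{b_0}\cdots x_{i-1}^{b_{i-1}}$. We claim that
\[
b_i\in\BSR^{(m)}(Sgu,x_i).
\]
Otherwise $x^bu\in\cD^{(m)}x_i^{b_i+1}gu$. By \eqref{tau}, $\tau(x^bu)$ is then a $k$-linear combination of elements $\tau(x^{b'}u)$ with $x^{b'}$ divisible by $gx_i^{b_i+1}$. All such $b'$ are lexicographically larger than $b$, which is a contradiction.

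Thus, once $b_0,\dots,b_{i-1}$ are fixed, there are at most $L$ possibilities for $b_i$. Hence $\dim Q\le L^{n+1}$.

The elements $\tau(x^bu)$ with $b\in[0,p^m)^{n+1}$ are exactly the components $u_a$ of $u$. The decomposition $\widetilde M=\bigoplus_ax^a\widetilde M_{(m)}$ respects the grading, so $u_a$ is homogeneous of degree $-|a|\in[-(n+1)p^m,0]$. By the graded Nakayama lemma, at most $L^{n+1}$ of these components generate $H$ over $S_m$. Comparing degrees, every $u_a$ is a combination of these generators whose coefficients have degree at most $n+1$ in $x_0^{p^m},\dots,x_n^{p^m}$. Therefore
\[
\dim(ku)_m\le\binom{2n+2}{n+1}L^{n+1}\qquad\text{for all }m\ge1.
\]

By Proposition~\ref{basic}, the submodule $\cD_{\A^{n+1}}u\subset\widetilde M$ is holonomic. Let $\sigma\colon\A^n\to\A^{n+1}$ be the map $x\mapsto(1,x)$. The image of $\sigma^*(\cD_{\A^{n+1}}u)\to\sigma^*\widetilde M=M$ is holonomic and contains $u$. Summing over the generators $u_l$ proves (4).
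\end{proof}

\section{Hypergeometric Modules}\label{S5}

\subsection{Direct Images along a Torus}
Let $T=\G_m^s$, with coordinates $y_1,\dots,y_s$, and put $S=R[y_1^{\pm1},\dots,y_s^{\pm1}]$. Let $\varepsilon_m\colon S\to S$ be the $R$-linear projector which fixes $y^v$ for $v\in p^m\Z^s$ and kills the other monomials. It is an operator of level $m$ which commutes with $\cD_X$, and $\varepsilon_{m+1}\varepsilon_m=\varepsilon_m\varepsilon_{m+1}=\varepsilon_{m+1}$. For a $\cD_{X\times T}$-module $L$, put
\begin{equation}\label{push}
\pi_+L=L\Big/\bigcup_m(1-\varepsilon_m)L=\varinjlim_m\varepsilon_mL ,
\end{equation}
where the transition maps are the $\varepsilon_{m+1}$.

This is the usual direct image $(\omega_T\otimes L)\otimes_{\cD_T}\cO_T$; cf.\ \cite{Haa88}. Indeed, the annihilator of $1\in\cO_T$ is $\bigcup_m\cD_T(1-\varepsilon_m)$, and each $\varepsilon_m$ is its own transpose with respect to the invariant volume form. The functor \eqref{push} is exact, so there are no higher derived functors.

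\begin{prop}\label{pushhol}
If $L$ is holonomic, then so is $\pi_+L$.
\end{prop}
\begin{proof}
On $S$, use the elements $e_iy^b$ with $b\in[0,p)^s$, and the corresponding product operators $C_{(i,b)}$. Let $W_m=W_m(0)$ be as in Lemma~\ref{absorb}. Denote images in $\pi_+L$ by a bar. Then $\overline W_m\subset(\pi_+L)_{(m)}$.

If $b\ne0$ and $v\in L_{(m+1)}$, then $\varepsilon_{m+1}(y^{bp^m}v)=0$. Hence \eqref{expand} becomes
\[
\bar u=\sum_ie_i^{p^m}\,\overline{C_{(i,0),m}(u)}\qquad(u\in L_{(m)}).
\]
This gives $\overline W_m\subset B^{[m]}\overline W_{m+1}$. Iterating it for any $u\in L$ gives $\bar u\in R\,\overline{(ku)_m}$, which lies in $R\overline W_m$ for $m\gg0$. So $(\overline W_m)_m$ is a bounded root.
\end{proof}

Together with Example~\ref{ex} and Propositions~\ref{basic} and~\ref{ops}, this proves (3)$\Rightarrow$(4) in Theorem~\ref{A} for every smooth affine $X$.

\subsection{Construction of the Integrand}
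\begin{proof}[Proof of Theorem~\ref{A}, (4)$\Rightarrow$(3)]
Let $X$ be any smooth affine variety, and let $(V_m)$ be a bounded root of $M$, with coefficient space $E\ni1$. Put $q=p^2$, so that $q\ge3$. Choose $r\ge1$ and elements $v_{m,1},\dots,v_{m,r}$ spanning $V_{2m}$. Then
\begin{equation}\label{matrix}
v_{m,i}=\sum_{j=1}^ra_{m,ij}^{\,q^m}\,v_{m+1,j}\qquad\text{with }a_{m,ij}\in E\cdot E^{[1]}.
\end{equation}
Fix a basis $(b_l)_l$ of $E\cdot E^{[1]}$, and write $a_{m,ij}=\sum_l\gamma_{m,ijl}\,b_l$ with $\gamma_{m,ijl}\in k$.

\medskip\noindent
\emph{Step 1: the rank one module.}
Let $I$ be the finite set of triples $\nu=(i,j,l)$. Let $T$ be the torus with coordinates $y_1,\dots,y_r$ and $(w_\nu)_{\nu\in I}$, and put $S=\cO(X\times T)$. Define
\[
z_0=-1+\sum_{\nu\in I}w_\nu^{-1},\qquad z_\nu=b_l\,y_j^{\,q}\,y_i^{-1}w_\nu\quad(\nu=(i,j,l)).
\]
Define sequences $c^0$ and $c^\nu$ by $c^0_{2m}=1$ and $c^\nu_{2m}=\gamma_{m,\nu}$, with all terms of odd index equal to zero. Put
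\[
L=z_0^*K(c^0)\otimes\bigotimes_{\nu\in I}z_\nu^*K(c^\nu).
\]
Pullbacks and tensor products commute with filtered colimits. Thus $L$ is the colimit of free rank one modules $S\ell_m$, where $\ell_m$ maps into $L_{(2m)}$ and
\[
\ell_m\mapsto g_m^{\,q^m}\ell_{m+1},\qquad g_m=\Bigl(\sum_{\nu\in I}w_\nu^{-1}\Bigr)\prod_{\nu\in I}(1+\gamma_{m,\nu}z_\nu).
\]
We record two properties of $g_m$.
\begin{itemize}
\item[(a)] Every $w_\nu$ occurs in $g_m$ only with exponents $-1$, $0$ and $1$.
\item[(b)] The constant term of $g_m$ with respect to the variables $w_\nu$ is $\sum_{i,j}a_{m,ij}\,y_j^{\,q}y_i^{-1}$.
\end{itemize}

\medskip\noindent
\emph{Step 2: its direct image.}
The transition map $S\ell_m\to S\ell_{m+1}$ commutes with operators of level $2m$. By \eqref{push} and cofinality of the diagonal,
\[
\pi_+L=\varinjlim_mG_m,\qquad G_m=\varepsilon_{2m}(S)\,\ell_m .
\]
The $R$-module $G_m$ is free with basis
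\[
[v,n]_m=(y^vw^n)^{q^m}\ell_m\qquad(v\in\Z^r,\ n\in\Z^I).
\]
Let $g_m(v,n)\in R$ be the coefficient of $y^vw^n$ in $g_m$. The transition map is
\begin{equation}\label{trans}
[v,n]_m\mapsto\sum_{v',n'}g_m(qv'-v,\,qn'-n)^{q^m}\,[v',n']_{m+1}.
\end{equation}

\medskip\noindent
\emph{Step 3: reduction to $r$ basis vectors.}
Write $|\cdot|$ for the maximum norm and $\delta_1,\dots,\delta_r$ for the standard basis of $\Z^r$. Consider a nonzero term in \eqref{trans}.

By (a), we have $|n'|\le(|n|+1)/q$. Since $q\ge3$, this gives $|n'|<|n|$ if $n\ne0$, and $n'=0$ if $n=0$.

Suppose that $n=0$. By (b), there are $i$ and $j$ with
\[
v'-\delta_j=(v-\delta_i)/q .
\]
Put $d(v)=\min_h|v-\delta_h|$. Then $d(v')\le(d(v)+1)/q$, so $d(v')<d(v)$ unless $d(v)=0$. If $v=\delta_h$, the divisibility of $\delta_h-\delta_i$ by $q$ forces $i=h$ and $v'=\delta_j$. Hence \eqref{trans} reads
\begin{equation}\label{core}
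[\delta_i,0]_m\mapsto\sum_ja_{m,ij}^{\,q^m}\,[\delta_j,0]_{m+1}.
\end{equation}

So the modules $G_m'=\bigoplus_iR\,[\delta_i,0]_m$ form a subsystem, and every basis vector of $G_m$ is carried into it after finitely many steps. Therefore $\pi_+L=\varinjlim_mG'_m$.

\medskip\noindent
\emph{Step 4: conclusion.}
By \eqref{matrix} and \eqref{core}, the rule $[\delta_i,0]_m\mapsto v_{m,i}$ defines an $R$-linear map $\pi_+L\to M$. It is surjective because $M=\bigcup_mRV_{2m}$.

Both the class of $[\delta_i,0]_m$ and the element $v_{m,i}$ lie in the $2m$-th descent. Hence the map commutes with $\cD^{(2m)}$ on the image of $G_m'$. Letting $m$ grow shows that it is $\cD$-linear. This completes the proof of Theorem~\ref{A}.
\end{proof}

\section{The Case of Stratified Bundles}\label{S6}

Let $Y$ be a smooth variety with function field $K$, and let $M$ be a stratified bundle on $Y$. Let $O\subset K$ be the local ring of a prime divisor on a normal birational model of $Y$, with uniformizer $t$. The ring $\cD_O^{(m)}=\End_{O^{p^m}}(O)$ acts on the generic fiber $M_K$.

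\begin{defn}
We say that $M$ is \emph{moderate along $O$} if there are an $O$-lattice $\Lambda\subset M_K$ and an integer $c$ such that
\[
\cD_O^{(m)}\Lambda\subset t^{-cp^m}\Lambda\qquad\text{for all }m.
\]
We say that $M$ is \emph{regular singular} if, for every such $O$, some lattice in $M_K$ is stable under all differential operators on $O$ which preserve every ideal $t^jO$ (cf.\ \cite{Gie75,Kin15}).
\end{defn}

\begin{prop}\label{moderate}
Let $X=\Spec R$ be a smooth affine variety, and let $\overline X$ be the normalization of its closure in a projective space. Let $M$ be a stratified bundle on $X$ which is moderate along each prime divisor in $\overline X\setminus X$. Then $M$ is holonomic.
\end{prop}
\begin{proof}
Let $n=\dim X$. Choose an effective ample Cartier divisor $H$ on $\overline X$ whose support contains $\overline X\setminus X$. Choose an identification $M_K=K^r$ under which $M\subset R^r$. Let $U$ be a finite-dimensional subspace generating $M$ over $R$.

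Let $O$ be the local ring of a boundary divisor. The maps $C_i$ extend to $K^p$-linear maps $K\to K^p$. Since $O$ is finite over $O^p$, there is an integer $c_1\ge0$ with $C_i(O)\subset(t^{-c_1}O)^{[1]}$ for all $i$. Hence
\[
C_i(t^{-b}O)\subset(t^{-\lceil b/p\rceil-c_1}O)^{[1]}\qquad(b\ge0).
\]
Put $c_2=2c_1+2$. By induction, every composite $P=C_{i_m,m-1}\cdots C_{i_1,0}$ maps $O$ into $(t^{-c_2}O)^{[m]}$. Thus $t^{c_2p^m}P\in\cD_O^{(m)}$. Since $M$ is moderate along $O$, the coordinates of the elements of $U_m$ have poles of order $O(p^m)$ along this divisor.

These coordinates are regular on $X$, and $\overline X$ is normal. Therefore there is an integer $c_3$ with
\[
U_m\subset H^0(\overline X,c_3p^mH)^r\qquad\text{for all }m.
\]

Choose a $p$-basis $x_1,\dots,x_n$ of $K$. The monomials $x^b$ with $b\in[0,p^m)^n$ form a basis of $K$ over $K^{p^m}$. By Frobenius descent, the sum $\sum_bx^bU_m\subset M_K$ is direct. It lies in $H^0(\overline X,c_4p^mH)^r$ for an integer $c_4$ independent of $m$. Hence
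\[
p^{mn}\dim U_m\le r\,h^0(\overline X,c_4p^mH)=O(p^{mn}).
\]
Proposition~\ref{basic} shows that $M$ is holonomic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
If $P\in\cD_O^{(m)}$, then
\[
t^{p^m}P(t^jO)\subset t^{p^m+p^m\lfloor j/p^m\rfloor}O\subset t^jO .
\]
So a regular singular stratified bundle is moderate along every $O$, with $c=1$. By Proposition~\ref{moderate}, it is holonomic on every affine open subset.

If $Y$ is proper, the valuative criterion gives a morphism $\Spec O\to Y$ for every $O$. The pullback of $M$ is a lattice stable under all of $\cD_O$. So $M$ is regular singular.

The remaining assertions follow from Proposition~\ref{ops}(3) and Theorems~\ref{A} and~\ref{B}.
\end{proof}

\end{document}
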